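\documentclass[letterpaper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label={(\alph*)}}

\newtheorem{tm}{Theorem}[section]
\newtheorem{pr}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[tm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bL}{\mathbb L}
\newcommand{\HH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title{Bohr--Sommerfeld bases for K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A fiber of a special Lagrangian fibration of a polarized K3 surface is called Bohr--Sommerfeld at level $m$ if the $m$-th power of the polarization has a parallel unitary section over it. Such a fiber determines a linear functional on holomorphic sections, by integration against the holomorphic volume form. We prove that these functionals form a basis of the dual of the space of holomorphic sections. This holds for every polarized K3 surface, every special Lagrangian fibration and every level, and it produces the theta functions proposed by Tyurin. We also show that the conclusion can be destroyed by a Hamiltonian isotopy, so the corresponding question of Weitsman for general real polarizations has a negative answer.

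The proof rests on a Hodge index theorem for closed currents with values in the prequantum line bundle. By H\"ormander's estimate, the holomorphic sections account for all positive directions of the intersection form. Bohr--Sommerfeld fibers span a null subspace, so no non-zero combination of them is orthogonal to the holomorphic sections.
\end{abstract}

\maketitle
\pagestyle{plain}
\tableofcontents

\section{Introduction}
Let $X$ be a K3 surface and let $\bL\to X$ be an ample line bundle. By Yau's theorem, $c_1(\bL)$ contains a unique Ricci-flat K\"ahler form $\omega$. Give $\bL$ a Hermitian metric whose Chern connection $D$ has curvature $-2\pi i\omega$, and let $\Omega$ be a holomorphic $2$-form with $\Omega\wedge\overline\Omega=2\omega^2$. Then
\[
\omega_1=\omega,\qquad \omega_2=\re\Omega,\qquad \omega_3=\im\Omega
\]
are the K\"ahler forms $\omega_a=g(I_a\cdot,\cdot)$ of one metric $g$ for three complex structures $I_1,I_2,I_3=I_1I_2$, the first being the given one. A surface in $X$ is \emph{special Lagrangian} if $\omega$ and $\im\Omega$ vanish on it, or equivalently, if it is a complex curve for $I_2$. A \emph{special Lagrangian fibration} is an elliptic fibration
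\[
p:(X,I_2)\to B\cong\mathbb P^1.
\]
It need not have a section, and its singular fibers may be of any type. We regard the fiber $F_b=p^*(b)$ as a divisor, so integrals over it are taken with multiplicities.

Let $m\ge1$ and write $\HH_m=H^0(X,\bL^m)$. A fiber is \emph{Bohr--Sommerfeld at level $m$} if $\bL^m$ has a continuous unitary section $e$ over its support which is parallel along the smooth locus. Let $B_m\subset B$ be the set of such fibers. Following Solomon--Yavetz~\cite{SY}, we attach to a Bohr--Sommerfeld fiber $\Gamma$, or to any closed oriented Bohr--Sommerfeld Lagrangian, the functional
\[
\psi_{\Gamma,e}\in\HH_m^\vee,\qquad \psi_{\Gamma,e}(s)=\int_\Gamma\frac se\,\Omega.
\]
Tyurin~\cite{Ty99,Ty00} proposed that the Bohr--Sommerfeld fibers should determine a distinguished basis of $\HH_m$, generalizing the theta functions of an abelian variety. We prove that they do.

\begin{tm}\label{tm:basis}
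For every special Lagrangian fibration of $X$ and every $m\ge1$, the functionals $\psi_{F_b,e_b}$, $b\in B_m$, form a basis of $\HH_m^\vee$.
\end{tm}

Thus for each $b\in B_m$ there is a unique \emph{theta function} $\vartheta_b\in\HH_m$ with $\psi_{F_c,e_c}(\vartheta_b)=\delta_{bc}$ for all $c\in B_m$. Changing $e_b$ multiplies $\vartheta_b$ by the same phase. So $e_b\mapsto\vartheta_b$ is a canonical isomorphism from the real quantization, the direct sum of the lines of parallel sections over the fibers, onto the K\"ahler quantization $\HH_m$.

Every pair $(X,\bL)$ has fibrations to which the theorem applies. Indeed, the lattice $c_1(\bL)^\perp$ is indefinite of rank $21$, so it contains a non-zero class of square zero. After multiplying $\Omega$ by a phase, this class is orthogonal to $\im\Omega$, and hence of type $(1,1)$ for $I_2$. A K3 surface with such a class is elliptic~\cite[Chapters 11 and 17]{Hu}.

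We deduce Theorem~\ref{tm:basis} from two results. The first, which is the main step, gives linear independence in a quantitative form. Let $\Delta=D^*D$ act on sections of $\bL^m$, and let $P$ be the $L^2$ projection onto $\HH_m$.

\begin{tm}\label{tm:half}
Let $F$ be a sum of finitely many distinct fibers, and let $e$ be a continuous parallel section of $\bL^m$ over its support. Define a distributional section $\delta$ by
\[
\langle\delta,f\rangle=\int_F\langle e,f\rangle\re\Omega,\qquad f\in C^\infty(X,\bL^m).
\]
Then $w=\Delta^{-1}\delta$ is square integrable, and $\|Pw\|^2\ge\frac12\|w\|^2$.
\end{tm}

\begin{pr}\label{pr:count}
The set $B_m$ has at least $2+\frac{m^2}2\int_X\omega^2$ elements.
\end{pr}

For generic fibrations the count of Bohr--Sommerfeld fibers goes back to Tyurin~\cite{Ty99}; see also~\cite{Ha}. We include a proof that covers all singular fibers.

Equality of dimensions does not by itself force the functionals to be a basis. The special Lagrangian condition cannot be dropped from Theorem~\ref{tm:basis}, because of the following.

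\begin{tm}\label{tm:flexible}
Let $X$ be a polarized K3 or abelian surface, and let $\Gamma\subset X$ be a closed connected oriented Lagrangian submanifold which is Bohr--Sommerfeld at level $m$. Then every element of $\HH_m^\vee$, and in particular zero, equals $\psi_{\Gamma',e'}$ for some $\Gamma'$ Hamiltonian isotopic to $\Gamma$.
\end{tm}

\subsection{Context}
A basic problem of geometric quantization is to compare the spaces obtained from real and K\"ahler polarizations. Their dimensions are known to agree in many cases, including Gelfand--Cetlin systems~\cite{GuS}, moduli spaces of flat $SU(2)$ connections~\cite{JW} and non-singular torus fibrations~\cite{An}. Weitsman~\cite{We} recently asked whether the currents of the Bohr--Sommerfeld leaves of a real polarization project to a basis of the holomorphic sections of $\bL\otimes K_X$. When $K_X$ is trivial, these projections are the Riesz representatives of the functionals $\psi_{\Gamma,e}$, up to a constant. So Theorem~\ref{tm:basis} gives a positive answer for special Lagrangian fibrations of K3 surfaces. Applying the isotopy of Theorem~\ref{tm:flexible} to a whole fibration gives a negative answer in general, even for non-singular fibrations of abelian surfaces.

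For linear fibrations of abelian varieties, the basis is computed by Fourier series; see~\cite{BMN}. K3 surfaces have no continuous symmetries, and the earlier results known to us are asymptotic. At a fixed level, Hattori~\cite{Ha} proved spectral convergence of the K\"ahler quantization to the real one as a fibration with nodal singular fibers collapses. Theta functions have also been constructed algebraically near maximal degenerations by Gross, Hacking, Keel and Siebert; see~\cite{GS,GHS}. Theorem~\ref{tm:basis} involves no degeneration. We do not know how its theta functions compare with the algebraic ones.

In the other asymptotic regime one fixes the Lagrangians and lets $m\to\infty$, as in Borthwick--Paul--Uribe~\cite{BPU} and Ioos~\cite{Io}. Our starting point is the method of Solomon--Yavetz~\cite{SY}. They extend $e$ off $\Gamma$, use H\"ormander's estimate to correct the extension to a peak section, and conclude that the functionals $\psi_{\Gamma,e}$ separate two given positive Lagrangians for large $m$. In our problem the number of Lagrangians grows like $m^2$, and their spacing $m^{-1}$ is smaller than the width $m^{-1/2}$ of a peak section. We keep the functionals, the extension and the $L^2$ estimate, but we apply the estimate to a potential for the current $e[\Gamma]$ and use it to determine the signature of an intersection form. The derivative formula of~\cite{SY} is used for Theorem~\ref{tm:flexible}.

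Two further ideas are borrowed. The Hermitian form on closed $\bL$-valued forms of middle degree, and its relation to H\"ormander's estimate, appear in Donaldson's work on Fano manifolds~\cite{Do}. We restrict this form to currents of type $(1,1)$ for the rotated complex structure $I_2$, where it has only finitely many positive directions. The doubling argument for Proposition~\ref{pr:count} imitates Tate's construction of the canonical height.

\subsection{Outline}
Section~\ref{sec:index} contains the index theorem, Proposition~\ref{pr:index}. In Section~\ref{sec:null} we show that a combination of Bohr--Sommerfeld fibers has self-intersection zero, which yields Theorem~\ref{tm:half}. In Section~\ref{sec:count} we prove Proposition~\ref{pr:count} by counting the zeros and poles of a cubic differential on $B$. Theorems~\ref{tm:basis} and~\ref{tm:flexible} are proved in Section~\ref{sec:proofs}.

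\section{An index theorem for closed currents}\label{sec:index}
In this section and the next we write $\bL$ for $\bL^m$ and $\HH$ for $\HH_m$, and we multiply $g$ by $2\pi m$. This does not affect Theorem~\ref{tm:half}, and it gives
\[
D^2=-i\omega_1.
\]
Types of differential forms refer to $I_2$, whereas holomorphic sections refer to $I_1$.

\subsection{Preliminary lemmas}
The forms $\omega_a$ span the self-dual forms, and $\omega_a\wedge\omega_b=2\delta_{ab}\vol$. The forms of type $(1,1)$ are spanned by $\omega_2$ and the anti-self-dual forms. Hermitian products $\langle\cdot,\cdot\rangle$ are linear in the first variable. For $\bL$-valued $2$-forms, the intersection form is
\[
(\alpha,\beta)=\int_X\alpha\wedge\overline\beta=\langle\alpha^+,\beta^+\rangle-\langle\alpha^-,\beta^-\rangle .
\]
For $\bL$-valued $1$-forms $\xi,\eta$, Stokes' theorem gives
\begin{equation}\label{eq:stokes}
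(D\xi,D\eta)=-\int_XD^2\xi\wedge\overline\eta=i\int_X\omega_1\wedge\xi\wedge\overline\eta.
\end{equation}
For a section $f$ of $\bL$, define
\[
d_af=-Df\circ I_a,\qquad \cD_af=D(d_af).
\]

\begin{lm}\label{lm:selfdual}
Let $A_af$ denote the anti-self-dual part of $\cD_af$. Then
\begin{align*}
\cD_1f&=-\tfrac12(\Delta f)\,\omega_1+A_1f,\\
\cD_2f&=-\tfrac12(\Delta f)\,\omega_2+if\omega_3+A_2f,\\
\cD_3f&=-\tfrac12(\Delta f)\,\omega_3-if\omega_2+A_3f.
\end{align*}
\end{lm}
\begin{proof}
Since $I_a$ is parallel,
\[
\cD_af(v,v')=-\nabla^2f(v,I_av')+\nabla^2f(v',I_av).
\]
Decompose the Hessian as $\nabla^2f=-\frac14(\Delta f)g-\frac i2f\omega_1+g(S\cdot,\cdot)$, with $S$ symmetric and trace-free. The three terms contribute
\[
-\tfrac12(\Delta f)\,\omega_a,\qquad \tfrac i2f\,g([I_1,I_a]\cdot,\cdot),\qquad g((SI_a+I_aS)\cdot,\cdot).
\]
We have $[I_1,I_2]=2I_3$ and $[I_1,I_3]=-2I_2$. The last term is anti-self-dual, because $\tr(I_b(SI_a+I_aS))=-2\delta_{ab}\tr S=0$ for every $b$.
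\end{proof}

Denote the $(1,1)$ part of $\cD_2f$ by
\begin{equation}\label{eq:M}
Mf=\cD_2f-if\omega_3=-\tfrac12(\Delta f)\,\omega_2+A_2f.
\end{equation}

\begin{lm}\label{lm:identities}
For smooth sections $f,f'$,
\begin{align}
(Mf,Mf')=(Mf,\cD_2f')&=-4\langle f,f'\rangle,\label{eq:MM}\\
(Mf,\cD_3f')&=2i\langle f,\Delta f'\rangle,\label{eq:M3}\\
\langle A_2f,A_2f'\rangle=\langle A_3f,A_3f'\rangle&=\tfrac12\langle\Delta f,\Delta f'\rangle+4\langle f,f'\rangle,\label{eq:AA}\\
\langle A_2f,A_3f'\rangle&=-3i\langle f,\Delta f'\rangle.\label{eq:A23}
\end{align}
\end{lm}
\begin{proof}
Let $a\in\{2,3\}$. Precomposition with $I_a$ preserves $4$-forms, reverses the sign of $\omega_1$, and takes $d_af$ to $Df$. So~\eqref{eq:stokes} gives
\[
(\cD_af,\cD_af')=-(D^2f,D^2f')=-2\langle f,f'\rangle.
\]
Precomposition with $I_2$ takes $d_3f'$ to $-d_1f'$. So, in the same way,
\[
(\cD_2f,\cD_3f')=(D^2f,\cD_1f')=i\langle f,\Delta f'\rangle.
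\]
By Lemma~\ref{lm:selfdual},
\[
(-if\omega_3,\cD_2f')=-2\langle f,f'\rangle,\qquad(-if\omega_3,\cD_3f')=i\langle f,\Delta f'\rangle.
\]
Adding these to the previous formulas, and using $Mf\wedge\omega_3=0$, we obtain~\eqref{eq:MM} and~\eqref{eq:M3}. Lemma~\ref{lm:selfdual} also gives
\begin{align*}
\langle(\cD_af)^+,(\cD_af')^+\rangle&=\tfrac12\langle\Delta f,\Delta f'\rangle+2\langle f,f'\rangle,\\
\langle(\cD_2f)^+,(\cD_3f')^+\rangle&=-2i\langle f,\Delta f'\rangle.
\end{align*}
Subtracting the corresponding intersection numbers yields~\eqref{eq:AA} and~\eqref{eq:A23}.
\end{proof}

The next lemma is H\"ormander's $L^2$ estimate in spectral form. Since the constant matters, we derive it from the identities above.

\begin{lm}\label{lm:gap}
We have $\Delta=2$ on $\HH$, and $\Delta\ge4$ on its orthogonal complement.
\end{lm}
\begin{proof}
The Bochner--Kodaira formula for $I_1$ reads $\Delta=2\overline\partial^*\overline\partial+2$. So $\Delta\ge2$, and the eigenspace for $2$ is $\HH$. Let $f$ be a unit eigensection with eigenvalue $\mu$. By~\eqref{eq:AA}, \eqref{eq:A23} and the Cauchy--Schwarz inequality, $3\mu\le\frac12\mu^2+4$. That is, $(\mu-2)(\mu-4)\ge0$.
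\end{proof}

\subsection{The index inequality}
An $\bL$-valued current $T$ of degree $2$ is \emph{closed} if $(T,D\eta)=0$ for all smooth $\bL$-valued $1$-forms $\eta$. Its \emph{trace} is the distributional section $\delta_T$ given by $\langle\delta_T,f\rangle=(T,f\omega_2)$.

\begin{df}
A \emph{presentation} of a closed current $T$ is a decomposition
\[
T=Mu+\rho,
\]
where $u$ is an $L^2$ section of $\bL$ and $\rho$ is an $\bL$-valued $L^2$ form of type $(1,1)$. Its \emph{self-intersection} is
\[
Q(u,\rho)=(\rho,\rho)+4\|u\|^2.
\]
\end{df}
If $u$ and $\rho$ are smooth, then $(T,Mu)=(T,\cD_2u)=0$, and~\eqref{eq:MM} shows that $Q(u,\rho)=(T,T)$.

\begin{pr}\label{pr:index}
Let $T$ be a closed current with a presentation $(u,\rho)$. Then $w=\Delta^{-1}\delta_T$ is square integrable, and
\[
Q(u,\rho)\le\tfrac43\left(\|Pw\|^2-\|w-Pw\|^2\right).
\]
\end{pr}
\begin{proof}
By continuity, \eqref{eq:MM} and~\eqref{eq:M3} hold for $f\in L^2$ and $f'$ smooth, and also for $f,f'\in W^{2,2}$. Since $(T,\cD_2v)=0$ and $\rho$ has type $(1,1)$, we get
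\[
(\rho,Mv)=4\langle u,v\rangle
\]
for smooth $v$, and hence for $v\in W^{2,2}$. Therefore
\begin{align*}
Q(u+v,\rho-Mv)&=(\rho,\rho)-8\re\langle u,v\rangle-4\|v\|^2+4\|u+v\|^2\\
&=Q(u,\rho).
\end{align*}
Write $\rho^+=a\omega_2$ and take $v=-2\Delta^{-1}a\in W^{2,2}$. By~\eqref{eq:M}, the form $\rho-Mv$ is anti-self-dual. So we may assume that $\rho$ is anti-self-dual. Then $\delta_T=-\Delta u$, so $w=-u$, and
\[
Q(u,\rho)=4\|u\|^2-\|\rho\|^2.
\]

Let $f_j$ be an orthonormal basis of eigensections of $\Delta$ with eigenvalues $\mu_j$, and put $u_j=\langle u,f_j\rangle$. The equation $(T,\cD_3f_j)=0$ and~\eqref{eq:M3} give
\[
\langle\rho,A_3f_j\rangle=2i\mu_ju_j.
\]
By~\eqref{eq:AA}, the forms $A_3f_j$ are mutually orthogonal, with squared norms $\frac12\mu_j^2+4$. Bessel's inequality now gives
\[
Q(u,\rho)\le\sum_j\left(4-\frac{8\mu_j^2}{\mu_j^2+8}\right)|u_j|^2.
\]
The coefficient equals $\frac43$ when $\mu_j=2$, and it is at most $-\frac43$ when $\mu_j\ge4$. The proposition follows from Lemma~\ref{lm:gap}.
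\end{proof}

\section{Self-intersection of Bohr--Sommerfeld fibers}\label{sec:null}
This section is devoted to Theorem~\ref{tm:half}. Let $F=F_{b_1}+\dots+F_{b_n}$ and $e$ be as in that theorem. Let $Z$ be the support of $F$, and let $r$ be the distance to $Z$.

An elliptic K3 surface has no multiple fibers. By Kodaira's classification~\cite{Ko}, \cite[Chapter 11]{Hu}, near each of its points $Z$ is given in suitable $I_2$-holomorphic coordinates by one of the equations
\begin{equation}\label{eq:models}
z_2=0,\quad z_1z_2=0,\quad z_1z_2(z_1-z_2)=0,\quad z_2^2=z_1^3,\quad z_2^2=z_1^4.
\end{equation}
In particular, $\vol\{r<t\}\le Ct^2$, so $r^{-\alpha}$ is integrable for $\alpha<2$. Let $b$ be a holomorphic coordinate centered at $b_j$, regarded also as a function near $F_{b_j}$. Then, for some $N$,
\begin{equation}\label{eq:loj}
r^N\le C|b|,\qquad |db|\le C|b|/r.
\end{equation}
The first estimate is \L ojasiewicz's inequality. For the second, note that locally $b$ is a unit times a polynomial $q$. Factoring the restrictions of $q$ to complex lines shows that $|dq/q|$ is at most $\deg q$ divided by the distance to $\{q=0\}$.

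\subsection{An almost parallel extension}

\begin{lm}\label{lm:extension}
The section $e$ extends to a $C^1$ section $\tilde e$ of $\bL$ over $X$, smooth away from $Z$, such that
\[
|\nabla\tilde e|\le Cr^{1/2},\qquad|\nabla^2\tilde e|\le Cr^{-1/2}.
\]
Moreover, $\tilde e\in W^{2,2}$.
\end{lm}
\begin{proof}
Work first in one of the charts~\eqref{eq:models}. We claim that for $x,y\in Z$, parallel transport along the straight segment from $y$ to $x$ takes $e(y)$ to $e(x)+O(|x-y|^{3/2})$. The section $e$ is parallel along paths in $Z$, and the curvature is bounded. So it suffices to join $y$ to $x$ by a path in $Z$ which, together with the segment, bounds a surface of area $O(|x-y|^{3/2})$.

In the first three models there is a path of length $O(|x-y|)$, which gives area $O(|x-y|^2)$. Consider then $z_2^2=z_1^k$ with $k\in\{3,4\}$, and write $x=(x_1,x_2)$, $y=(y_1,y_2)$. Lift the segment from $y_1$ to $x_1$ to a path in $Z$ starting at $y$. Since $dz_2/dz_1$ is bounded on $Z$, the lift has length $O(|x-y|)$. If it ends at $x$, we are done. Otherwise it ends at $x'=(x_1,-x_2)$, and so $|x_2|\le C|x-y|$. Continue from $x'$ to $x$ through the origin, along the curves $t\mapsto(t^2x_1,\pm t^kx_2)$. These curves and the segment $[x',x]$ bound the surface
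\[
(t^2x_1,st^kx_2),\qquad 0\le t\le1,\quad -1\le s\le1,
\]
whose area is at most $2|x_1||x_2|=2|x_2|^{1+2/k}\le C|x-y|^{3/2}$. The remaining loop, through $y,x'$ and $x$, has length $O(|x-y|)$. This proves the claim.

Choose a unitary frame in which $D=d-i\lambda$. The claim gives
\[
|e(x)-e(y)-i\lambda_y(x-y)e(y)|\le C|x-y|^{3/2},\qquad x,y\in Z.
\]
In particular $\lambda e$ is Lipschitz on $Z$, so $(e,i\lambda e)$ is a Whitney jet of class $C^{1,1/2}$. Whitney's theorem~\cite[Chapter VI, \S2.3]{St} extends it to a $C^{1,1/2}$ function which is smooth off $Z$, with second derivatives $O(r^{-1/2})$. The covariant derivative of the extension vanishes on $Z$, so it is $O(r^{1/2})$.

Two such local extensions differ by $O(r^{3/2})$. So the estimates survive patching with a partition of unity. Finally, $\nabla\tilde e$ is bounded and $Z$ has real codimension two. Hence the distributional second derivative of $\tilde e$ agrees with the pointwise one, which is in $L^2$.
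\end{proof}

\subsection{A logarithmic potential}
Define the current $T=e[F]$ by
\[
(T,\beta)=\int_F\langle e,\beta\rangle.
\]
On the normalization of each component of $Z$, the connection is flat and $e$ is a smooth parallel section. So $T$ is closed by Stokes' theorem.

\begin{lm}\label{lm:null}
The current $T$ has a presentation with $Q(u,\rho)=0$.
\end{lm}
\begin{proof}
Let $h$ be a real function on $B$ which is smooth away from the points $b_j$ and equals $\frac1{2\pi}\log|b|$ near each of them. Let $h_\epsilon$ be obtained from $h$ by convolving near each $b_j$ with a radial bump function of radius $\epsilon$. Then $h_\epsilon=h$ outside the discs $|b|<\epsilon$, and
\[
|h_\epsilon|\le\min(|h|,C|\log\epsilon|),\qquad|dh_\epsilon|\le|dh|.
\]
We use the same notation for pullbacks to $X$. We have $dd_2h_\epsilon=\eta_\epsilon-\eta$. Here $\eta$ is a fixed smooth $2$-form on $B$, and $\eta_\epsilon\ge0$ is supported in the discs and has mass one in each. By the Poincar\'e--Lelong formula, the pullback of $\eta_\epsilon$ converges to $[F]$ in the sense of measures.

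Put $u_\epsilon=h_\epsilon\tilde e\in W^{2,2}$ and $T_\epsilon=\tilde e\,\eta_\epsilon$. The Leibniz rule gives $T_\epsilon=Mu_\epsilon+\rho_\epsilon$, where
\begin{equation}\label{eq:rho}
\rho_\epsilon=\tilde e\,\eta-\left(dh_\epsilon\wedge d_2\tilde e+D\tilde e\wedge d_2h_\epsilon\right)^{1,1}-h_\epsilon M\tilde e.
\end{equation}
By~\eqref{eq:loj} and Lemma~\ref{lm:extension},
\[
|\rho_\epsilon|\le Cr^{-1/2}(1+|\log r|),
\]
and the right side is in $L^2$. By dominated convergence, $u_\epsilon\to u$ and $\rho_\epsilon\to\rho$ in $L^2$ for some $u,\rho$. Since $\tilde e$ is continuous, $T_\epsilon\to T$. Thus $T=Mu+\rho$ is a presentation.

Forms of degree greater than two on $B$ vanish. So $(T_\epsilon,T_\epsilon)=0$, and~\eqref{eq:MM} gives
\begin{equation}\label{eq:approx}
-4\|u_\epsilon\|^2=(Mu_\epsilon,Mu_\epsilon)=(\rho_\epsilon,\rho_\epsilon)-2\re(\rho_\epsilon,T_\epsilon).
\end{equation}
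For the same reason, only the last term of~\eqref{eq:rho} pairs non-trivially with $T_\epsilon$. Hence
\[
(\rho_\epsilon,T_\epsilon)=-\int_B\left(\int_{F_b}\langle M\tilde e,\tilde e\rangle\right)h_\epsilon\eta_\epsilon.
\]
On a fiber $F_b$ with $0<|b|<\epsilon$, the form $M\tilde e$ restricts to $Dd_2\tilde e$. All fibers have the same area. So Stokes' theorem, Lemma~\ref{lm:extension} and~\eqref{eq:loj} give
\[
\left|\int_{F_b}\langle M\tilde e,\tilde e\rangle\right|\le C\sup_{F_b}|\nabla\tilde e|^2\le C\epsilon^{1/N}.
\]
Therefore $(\rho_\epsilon,T_\epsilon)=O(\epsilon^{1/N}|\log\epsilon|)$. The lemma follows on letting $\epsilon\to0$ in~\eqref{eq:approx}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:half}]
The distribution $\delta$ is the trace of $T$. By Proposition~\ref{pr:index} and Lemma~\ref{lm:null}, $w$ is square integrable and $\|w-Pw\|^2\le\|Pw\|^2$.
\end{proof}

\section{The number of Bohr--Sommerfeld fibers}\label{sec:count}
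We now prove Proposition~\ref{pr:count}, returning to the normalization of the introduction. We write $F_b$ also for the support of a fiber.

\subsection{Action coordinates}
Let $B^\circ\subset B$ be the set of regular values of $p$. The form $\Theta=\omega_1-i\omega_3$ is holomorphic for $I_2$. A locally constant family of classes $\gamma\in H_1(F_b;\Z)$ defines a holomorphic $1$-form $\varpi_\gamma(v)=\int_\gamma\iota_v\Theta$ on $B^\circ$. Write the holonomy of $\bL$ along $\gamma$ as $\exp(2\pi ia_\gamma)$. Then $da_\gamma=\re\varpi_\gamma$. For a suitably ordered basis $\gamma_1,\gamma_2$ and a local coordinate $b$,
\[
\varpi_1=\kappa\,db,\qquad\varpi_2=\tau\kappa\,db,\qquad\kappa\ne0,\quad\im\tau>0.
\]
So $a=(a_1,a_2)$ are local coordinates on $B^\circ$, in which $B_m$ is the lattice $\frac1m\Z^2$. Since $\omega$ vanishes on the fibers, the fiber integral of $\frac12\omega^2$ is $|da_1\wedge da_2|$. Counting lattice points in finitely many disjoint coordinate rectangles gives
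\begin{equation}\label{eq:weyl}
\liminf_{m\to\infty}\frac{\#B_m}{m^2}\ge\frac12\int_X\omega^2.
\end{equation}

Now center $b$ at an arbitrary point of $B$, and work on the slit disc $0\le\arg b\le2\pi$. We recall the behavior of the periods from~\cite{Ko}; see also~\cite{He}. The basis can be chosen so that, as $b\to0$,
\[
\kappa=b^{\alpha-1}(c+o(1)),\qquad c\ne0,\quad0<\alpha\le1,
\]
and either $\tau$ converges in the upper half plane, or $\tau=\frac k{2\pi i}\log b+O(1)$ with $k\ge1$. If $F_0$ is smooth or of type $\mathrm I_k$, then $\alpha=1$. In type $\mathrm I_k$ with $k\ge1$, the cycle $\gamma_1$ vanishes and $\gamma_2$ specializes to a generator of $H_1(F_0;\Z)$. Fibers of all other types are simply connected.

Stokes' theorem, applied to the chain swept out by $\gamma_j$ over a radius, gives
\[
a_j=a_j^0+\re\int_0^b\varpi_j,
\]
where $\exp(2\pi ia_j^0)$ is the holonomy along the specialization of $\gamma_j$ to $F_0$. Thus $0\in B_m$ if and only if $ma^0\in\Z^2$. We take $a^0_j=0$ whenever this holonomy is trivial. Put
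\[
\xi=(a_1-a_1^0)\tau-(a_2-a_2^0).
\]

\begin{lm}\label{lm:euler}
As $b\to0$, we have $\xi\to0$ and
\[
\frac{i\,\overline\xi}{\kappa\im\tau}=\frac b\alpha\,(1+o(1)).
\]
\end{lm}
\begin{proof}
Let $G=\int_0^b\varpi_1=\alpha^{-1}b\kappa(1+o(1))$. Then $\int_0^b\varpi_2=\tau G+E$, where
\[
E=\int_0^b(\tau(t)-\tau(b))\kappa(t)\,dt.
\]
If $\tau$ converges, then $E=o(|b\kappa|)$. Otherwise $|\tau(t)-\tau(b)|\le C(1+\log|b/t|)$, so $E=O(|b\kappa|)$, while $\im\tau\to\infty$. In both cases $E=o(|b\kappa|\im\tau)$. Now
\[
\overline\xi=\overline\tau\re G-\re(\tau G)-\re E=-iG\im\tau-\re E.
\]
This gives the asymptotic formula. It also gives $|\xi|\le C|b|^\alpha\big|\log|b|\big|$.
\end{proof}

\subsection{A cubic differential}
For $b\in B^\circ$, consider the set
\[
S_b=\{v\in T_bB\;|\;da_\gamma(v)\equiv a_\gamma(b)\bmod\Z\text{ for all }\gamma\}.
\]
It is a translate of a lattice in the complex line $T_bB$, and it contains zero exactly when $b\in B_1$. So
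\[
Y(b)=\sum_{v\in S_b}v^{-3}
\]
is a continuous section of $K_B^3$ over $B^\circ\setminus B_1$. Put $z=a_1\tau-a_2$. Solving the two linear equations for $v$ shows that $S_b$ consists of the vectors
\[
\frac{i\,\overline\zeta}{\kappa\im\tau}\,\frac\partial{\partial b},\qquad\zeta\in z+\Z+\tau\Z.
\]
Hence, in terms of the Weierstrass function,
\begin{equation}\label{eq:Y}
Y=-\frac12\left(\frac{\kappa\im\tau}i\right)^3\overline{\wp'(z;\tau)}\;db^3.
\end{equation}
The zeros of $\wp'$ are the three half-periods. So $Y$ vanishes precisely at the points of $B^\circ$ that lie in $B_2\setminus B_1$.

\begin{lm}\label{lm:winding}
Every point of $B$ has a punctured neighborhood on which $Y$ is defined and non-zero. The winding number of $Y$ is $-3$ at points of $B_1$, it is $1$ at points of $B_2\setminus B_1$, and it is $0$ elsewhere.
\end{lm}
\begin{proof}
Center $b$ at the point. We have $z=z^0+\xi$, where $z^0=a_1^0\tau-a_2^0$.

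Suppose $0\in B_1$. Then $z^0=0$. Since $\im\tau$ is bounded below, $\wp'(\xi;\tau)=-2\xi^{-3}+O(1)$. By~\eqref{eq:Y} and Lemma~\ref{lm:euler},
\[
Y=\alpha^3b^{-3}(1+o(1))\,db^3.
\]

Suppose $0\notin B_1$. Then $F_0$ is not simply connected. So either it is smooth, or it has type $\mathrm I_k$ and $a_1^0=0$. In both cases $\kappa\to c\ne0$, and $z^0$ has a limit $z_*$. Near $z_*$, the functions $\wp'(\cdot\,;\tau)$ converge uniformly to a holomorphic function $W$. In the first case $W=\wp'(\cdot\,;\tau(0))$, and in the second $W(z)=-2\pi^3\cos(\pi z)/\sin^3(\pi z)$. Thus $W(z_*)=0$ if and only if $0\in B_2$, and the zero is then simple.

If $0\notin B_2$, it follows that $Y/(\im\tau)^3$ has a non-zero limit. If $0\in B_2$, then $z^0$ is a half-period for every $\tau$, so $\wp'(z;\tau)=(W'(z_*)+o(1))\xi$. By Lemma~\ref{lm:euler}, $Y=(\im\tau)^4\,b\,(c'+o(1))\,db^3$ with $c'\ne0$.
\end{proof}

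\begin{proof}[Proof of Proposition~\ref{pr:count}]
By Lemma~\ref{lm:winding} and compactness, $B_2$ is finite. The winding numbers of $Y$ add up to $\deg K_B^3=-6$. Thus $(\#B_2-\#B_1)-3\,\#B_1=-6$, that is,
\[
\#B_2-2=4(\#B_1-2).
\]
The same identity holds with $(\bL,\omega,\Omega)$ replaced by $(\bL^n,n\omega,n\Omega)$ for any $n\ge1$. Iterating, we get $\#B_m-2=4^{-k}(\#B_{2^km}-2)$ for all $k$. Let $k\to\infty$ and apply~\eqref{eq:weyl}.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}
\subsection{The fibers give a basis}
\begin{proof}[Proof of Theorem~\ref{tm:basis}]
Suppose that $\sum_bc_b\psi_{F_b,e_b}=0$. Apply Theorem~\ref{tm:half} to the parallel section $e$ which equals $\overline c_be_b$ on $F_b$. Since $\Omega=\re\Omega$ on the fibers, for $s\in\HH_m$ we have
\[
\overline{\langle\delta,s\rangle}=\sum_bc_b\psi_{F_b,e_b}(s)=0.
\]
The space $\HH_m$ is an eigenspace of $\Delta$, so $Pw=0$. Theorem~\ref{tm:half} gives $w=0$, and hence $\delta=0$. The fibers are disjoint and $\re\Omega$ is positive on them, so every $c_b$ vanishes. Thus the functionals are linearly independent.

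By the Riemann--Roch and Kodaira vanishing theorems,
\[
\dim\HH_m=2+\frac{m^2}2\int_X\omega^2.
\]
By Proposition~\ref{pr:count} there are at least this many functionals, so they form a basis.
\end{proof}

\subsection{Failure after a Hamiltonian isotopy}
Let $\Gamma_t$ be the image of $\Gamma$ under the flow of the vector field $v$ with $\iota_v\omega=dH$. Transport a parallel section $e$ of $\bL|_\Gamma$ by solving $\frac D{dt}e_t=2\pi iHe_t$ along trajectories. Then $e_t$ is parallel on $\Gamma_t$, and
\begin{equation}\label{eq:derivative}
\frac d{dt}\psi_{\Gamma_t,e_t}(s)=-2\pi i\int_{\Gamma_t}H\,\frac s{e_t}\,\Omega,\qquad s\in\HH_1.
\end{equation}
This is~\cite[Proposition 2.13]{SY}. It is stated there for positive Lagrangians, but the proof uses only Cartan's formula, Stokes' theorem and the identity $D(s\Omega)=0$.

\begin{proof}[Proof of Theorem~\ref{tm:flexible}]
Replacing $\bL$ by $\bL^m$, we may assume $m=1$. Let $\ell=\dim\HH_1$. We will change $\psi_{\Gamma,e}$ by winding a piece of $\Gamma$ many times along a loop.

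Choose Darboux coordinates near a point of $\Gamma$ in which
\[
\omega=d\lambda,\qquad\lambda=\mu\,d\theta-y\,dx,\qquad\Gamma=\{\theta=y=0\}.
\]
Extend a short arc of the $\theta$-axis to an embedded loop $c:\R/\Z\to X$ that meets $\Gamma$ only at $c(0)$. Arrange that outside the arc $c$ passes through $\ell$ points at which no non-zero section in $\HH_1$ vanishes simultaneously. By inserting small coils, arrange also that the holonomy of $\bL$ along $c$ is trivial. Extend $e(c(0))$ to a parallel section $\hat e$ along $c$.

The map $V\mapsto\Omega(\dot c,V)$ identifies the symplectic normal bundle of $c$ with the trivial bundle $\C$. Let $V$ be a nowhere vanishing section of this bundle that equals $\partial_x$ on the arc, and define
\[
w_V(s)=\int_0^1\frac s{\hat e}\,\Omega(\dot c,V)\,d\theta.
\]
Off the arc, $\Omega(\dot c,V)$ is an arbitrary nowhere vanishing complex function. Such functions are dense, so by the choice of $c$ the functionals $w_V$ are dense in $\HH_1^\vee$.

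By the isotropic neighborhood theorem, the coordinates near $c(0)$ extend to Darboux coordinates on a thin tube $U$ around $c$, with $\theta\in\R/\Z$ and $\partial_x=V$ along $c$. We may assume $\Gamma\cap U=\{\theta=y=0\}$. Since the holonomy along $c$ is trivial, $\hat e$ extends to a unitary section over $U$ with $D\hat e=-2\pi i\lambda\hat e$. It agrees with $e$ on $\Gamma\cap U$.

Let $a\in C_c^\infty(\R)$ be non-zero, and let $\chi(x,y)$ be a bump function concentrated near the origin, with Hamiltonian flow $\phi_t$ on the plane. For large $R$, the Hamiltonian $H=a(R\mu)\chi(x,y)$ is supported in $U$. Since $\mu$ and $\chi$ are conserved, $\Gamma_t\cap U$ is parameterized by $(\nu,q)$ as follows:
\[
\mu=\nu/R,\qquad\theta=-Rt\,a'(\nu)\chi(q,0),\qquad(x,y)=z_t(\nu,q):=\phi_{ta(\nu)}(q,0).
\]
In this parameterization the pullback of $\lambda$ does not depend on $R$. So $e_t=\exp(2\pi iS_t)\hat e$, where $S_t(\nu,q)$ is independent of $R$ and $S_0=0$.

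Write $s\Omega/\hat e=d\theta\wedge\beta+\beta'$, with $\beta$ and $\beta'$ free of $d\theta$. Let $\beta_0$ be the average over $\theta$ of the restriction of $\beta$ to $\{\mu=0\}$. It is a $1$-form in $x,y$, and $\beta_0(\partial_x)=w_V(s)$ at the origin. Fix $t>0$. By the Riemann--Lebesgue lemma on the set where $d(a'\chi)\ne0$,
\begin{align*}
\lim_{R\to\infty}\frac1R\int_{\Gamma_t}H\,\frac s{e_t}\,\Omega
&=-t\int a\chi\exp(-2\pi iS_t)\,d(a'\chi)\wedge z_t^*\beta_0\\
&=\pm t\int_\R(a')^2\,d\nu\int_{y=0}\chi^2\beta_0+O(t^2).
\end{align*}
The sign depends only on the orientation of $\Gamma$, and the quantities on the left are bounded uniformly in $R$ and $t\in[0,1]$. Integrating~\eqref{eq:derivative} up to a time $t_0\le1$, we obtain
\[
\psi_{\Gamma_{t_0},e_{t_0}}=\psi_{\Gamma,e}+Rw+o(R)
\]
for some $w\in\HH_1^\vee$. Suppose $w_V\ne0$. If we choose first the support of $\chi$ and then $t_0$ small enough, the direction of $w$ is as close as we like to that of $\mp iw_V$.

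Carry out this construction in $2\ell+1$ disjoint tubes, so that the resulting vectors $w_0,\dots,w_{2\ell}$ span a simplex in $\HH_1^\vee\cong\R^{2\ell}$ with the origin in its interior. Each $w\in\HH_1^\vee$ can be written uniquely as $\sum R_jw_j$ with $\min R_j=0$, and the $R_j$ depend continuously on $w$. Fix a large $R_*$, and let $\Phi(w)$ be the functional obtained by using the parameter $R_*+R_j$ in the $j$-th tube. The contributions of the tubes add. So $\Phi$ is continuous and $\Phi(w)=w+o(|w|)$ as $w\to\infty$. By Brouwer's theorem, $\Phi$ is surjective.
\end{proof}

\end{document}
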